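\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title{On decoherence in the Hartree equation for density matrices with a trapping potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large time behavior of all solutions of small trace, and of any rank, of the Hartree equation for density matrices in $\R^3$ with a trapping potential. The potential may have any finite number of simple nonresonant eigenvalues. The coherences between bound levels are radiated away and the solution converges locally to a stationary state. A small stationary state is stable exactly when its occupation numbers do not increase with the energy. Both results rest on a nonlinear Fermi Golden Rule. For compactly supported potentials we prove this rule for an open and dense set of pair interactions.
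\end{abstract}

\section{Introduction}

The subject of this paper is the Hartree, or reduced Hartree--Fock, equation
\begin{equation}\label{eq:H}
\im\dot\gamma=[H+w*\rho_\gamma,\gamma],\qquad \gamma(0)=\gamma_0\ge0 .
\end{equation}
Here $H=-\Delta+V$, $\gamma(t)$ is a trace class operator on $L^2(\R^3)$, and $\rho_\gamma(x)=\gamma(x,x)$. If we write $\gamma=\sum_k|u_k\rangle\langle u_k|$ and $u=(u_k)\in L^2(\R^3,\hh)$, with $\hh=\ell^2$, then \eqref{eq:H} becomes
\begin{equation}\label{eq:u}
\im\dot u=Hu+\cN(u),\qquad \cN(u)=(w*|u|^2)u,\qquad u(0)=u_0 .
\end{equation}
We denote by $(\cdot|\cdot)$ the inner product of $\hh$, linear in the first entry, and we set $\langle f,g\rangle=\int fg\,dx$. Our hypotheses are these.

\begin{itemize}
\item[(H1)] $V$ and $w$ are real Schwartz functions, and $w$ is even.
\item[(H2)] The eigenvalues of $H$ are $e_1<\dots<e_n<0$, with $n\ge2$, and they are simple. The threshold $0$ is not an eigenvalue and not a resonance.
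\item[(H3)] For some integer $N$ with $N\min_j(e_{j+1}-e_j)>|e_1|$, we have $\sum k_je_j\ne0$ for all $k\in\Z^n$ with $0<\sum|k_j|\le2N+2$.
\item[(H4)] The Fermi Golden Rule (FGR) holds: the finitely many nonnegative matrices in \eqref{eq:FGR} below are invertible.
\end{itemize}

Let $\phi_1,\dots,\phi_n$ be real normalized eigenfunctions of $H$, and let $\Sigma=\{f:\langle x\rangle^4f\in H^2(\R^3)\}$. The eigenfunctions generate an $n$-parameter family of equilibria.

\begin{proposition}[Stationary states]\label{prop:stat}
For $p$ near $0$ in $\R^n$ there are real $\phi_j(p)\in\Sigma$ and $E_j(p)\in\R$, smooth in $p$ and equal to $\phi_j$ and $e_j$ at $p=0$, such that $\|\phi_j(p)\|_{L^2}=1$ and
\[
H_p\phi_j(p)=E_j(p)\phi_j(p),\qquad H_p:=H+w*\sum_kp_k\phi_k(p)^2 .
\]
If all $p_j\ge0$, then $\gamma_p:=\sum_jp_j|\phi_j(p)\rangle\langle\phi_j(p)|$ is a stationary solution of \eqref{eq:H}.
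\end{proposition}

This is the first step in the proof of Proposition \ref{prop:profile}. The energy is
\[
E(\gamma)=\tr(H\gamma)+\tfrac12\langle w*\rho_\gamma,\rho_\gamma\rangle .
\]
Our main result says that, locally, every small solution approaches one of the $\gamma_p$.

\begin{theorem}\label{thm:main}
Under (H1)--(H4) there is $\epsilon_0>0$ with the following property. If $\tr\gamma_0=\|u_0\|_{L^2}^2<\epsilon_0^2$, there are $p_+\in[0,\infty)^n$, $\eta_+\in L^2(\R^3,\hh)$ and $z_j\in C^1(\R,\hh)$ such that, as $t\to+\infty$,
\begin{equation}\label{eq:asy}
\Big\|u(t)-\sum_j\phi_j(p_+)z_j(t)-e^{\im t\Delta}\eta_+\Big\|_{L^2}\to0,\qquad (z_a(t)|z_b(t))\to p_{+a}\delta_{ab}.
\end{equation}
Moreover:
\begin{itemize}
\item[(1)] $1_K(\gamma(t)-\gamma_{p_+})1_K\to0$ in trace norm for every compact $K\subset\R^3$.
\item[(2)] For each $l\le n$, the $l$-th largest entry of $p_+$ is at most the $l$-th largest eigenvalue of $\gamma_0$. In particular at most $\operatorname{rank}\gamma_0$ levels stay occupied.
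\item[(3)] If $u_0\in H^1$, with no restriction on its $H^1$ norm, then $\eta_+\in H^1$, the first limit in \eqref{eq:asy} holds in $H^1$, and $E(\gamma_0)=E(\gamma_{p_+})+\|\nabla\eta_+\|_{L^2}^2$.
\end{itemize}
\end{theorem}

By scaling, the theorem covers all data with $\tr\gamma_0\le1$ when $w$ is replaced by $\lambda w$ with $\lambda\neq0$ small. For $\lambda=0$ it is false, since superpositions of eigenfunctions then oscillate forever.

Theorem \ref{thm:main} allows us to decide which of the $\gamma_p$ are stable. Put $\|A\|_E=\tr|\langle\nabla\rangle A\langle\nabla\rangle|$. We call $\gamma_p$ \emph{stable} if $\sup_t\|\gamma(t)-\gamma_p\|_E\to0$ as $\|\gamma_0-\gamma_p\|_E\to0$.

\begin{theorem}\label{thm:stab}
Under (H1)--(H4), for small $p\in[0,\infty)^n$ the state $\gamma_p$ is stable if and only if $p_1\ge p_2\ge\dots\ge p_n$.
\end{theorem}

The last result removes (H4) for generic interactions.

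\begin{theorem}\label{thm:gen}
Let $V\in C_c^\infty(\R^3,\R)$ satisfy (H2) and (H3). On the space of real even Schwartz functions $w$, (H4) fails only on the zero set of a nonzero continuous polynomial. So (H4), and with it Theorems \ref{thm:main} and \ref{thm:stab}, holds for an open and dense set of $w$.
\end{theorem}

When $\gamma_0$ has rank one, claim (2) of Theorem \ref{thm:main} says that a single standing wave is selected. For the scalar cubic NLS, asymptotics of this kind are due to Gustafson, Nakanishi and Tsai \cite{GNT} for one eigenvalue, to Tsai and Yau \cite{TY} and Soffer and Weinstein \cite{SW} for two, and to Cuccagna and Maeda \cite{CM1,CM2} for any number. With two or more eigenvalues an FGR is assumed. The damping mechanism goes back to Sigal \cite{Si}.

For higher rank, the asymptotic results we know concern regimes without bound states. They treat solutions near the vacuum \cite{PS,KLYY1,KLYY2} or near homogeneous equilibria \cite{LS,NY}. In the presence of bound states, Lenzmann and Lewin \cite{LL} conjecture that all weak limits of a solution of the scalar Hartree equation for an atom are stationary. They prove time averaged bounds on the local mass, also in Hartree--Fock theory. Theorem \ref{thm:main} gives convergence to a single stationary state, for any rank, in the short range and weakly coupled setting.

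The condition in Theorem \ref{thm:stab} is the passivity condition of Pusz and Woronowicz \cite{PW}. Its sufficiency is an energy--Casimir argument, in the spirit of \cite{MRW}. The new part is that every population inversion, however slight, is unstable.

The status of the FGR as a hypothesis is discussed in the survey \cite{CM3}. Bambusi and Cuccagna \cite{BC} prove its genericity for Klein--Gordon equations by varying, at each order, a new Taylor coefficient of the nonlinearity. Here the nonlinearity is cubic and one function $w$ has to serve at all orders.

Our starting point is the strategy of \cite{CM1}, from which we take three ideas. One keeps the nonlinear bound states exactly, and aims to prove decay only of products of distinct modes. The FGR is a square because the equation is conservative. Once the asymptotics are known, the conservation laws give instability. In place of the Darboux and Birkhoff transformations of \cite{CM1} we use a refined profile, a device introduced in \cite{CM2}.

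For density matrices the products in question are the coherences $Z_{ab}=(z_a|z_b)$, $a\ne b$. In rank one they satisfy relations such as $Z_{32}Z_{21}=|z_2|^2Z_{31}$. These relations are lost in higher rank, which has two consequences.

First, the reduced dynamics contains cycles like $Z_{12}Z_{23}Z_{31}$, which move mass between the levels and for which we have no integrability in time. We obtain the convergence of the populations from the conservation of the Gram operator of the orbitals.

Second, many unrelated monomials radiate at the same frequency, and their radiation could cancel. Lemma \ref{lem:comb} uses the Cauchy--Schwarz inequality to discard most of them. For the remaining ones, each coherence involves a level deeper than the level being ionized. This is exactly what we need in Section \ref{sec:gen}, where we place the interaction far from the trap and compute the FGR in the limit.

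We do not treat large trace, Coulomb tails or multiple eigenvalues. Theorem \ref{thm:main} cannot hold as stated for the Hartree--Fock equation with exchange term, because there rank one solutions evolve linearly.

\section{Notation, linear theory and resonant sets}

\subsection{Notation and linear theory}

We write $\hat f(\xi)=\int e^{-\im\xi\cdot x}f\,dx$, and $P_c$ for the projection on the continuous subspace of $H$. Constants may depend on $V$ and $w$. Function spaces are $\hh$-valued when the context requires it. We use three standard facts, valid under (H1) and (H2).

\begin{itemize}
\item[(L1)] For $\omega<0$ the map $H-\omega:\Sigma\to\langle x\rangle^{-4}L^2$ is Fredholm of index $0$. Its kernel is spanned by $\phi_k$ if $\omega=e_k$, and is trivial otherwise.
\item[(L2)] (Strichartz estimates, \cite{KT,Y}.) If $\im\dot\eta=H\eta+P_cF$ and $\eta(0)=P_c\eta(0)$, then for $k=0,1$ and any $T$
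\[
\|\eta\|_{L^\infty([0,T],H^k)}+\|\eta\|_{L^2([0,T],W^{k,6})}\lesssim\|\eta(0)\|_{H^k}+\|F\|_{L^2([0,T],W^{k,6/5})} .
\]
The same holds for $-\Delta$, without $P_c$. These bounds pass to $\hh$-valued functions: apply them to $\sum g_l\eta_l$, with $g_l$ independent Gaussians, and average.
\item[(L3)] (Limiting absorption, \cite{Ag}.) For $f,g\in\Sigma$, the spectral measure of $H$ associated to $P_cf$ and $P_cg$ has a density, continuous in $\lambda>0$, given by
\[
\langle\delta(H-\lambda)f,\bar g\rangle=\frac1{16\pi^3\sqrt\lambda}\int_{|\xi|^2=\lambda}\widehat{f_\lambda}\,\overline{\widehat{g_\lambda}}\,d\sigma,\qquad f_\lambda:=f-V(H-\lambda-\im0)^{-1}f .
\]
\end{itemize}

\subsection{Resonant sets}

For $z=(z_1,\dots,z_n)\in\hh^n$ let $Z_{ab}=(z_a|z_b)$ and $p_a=Z_{aa}$. A multi-index is a family $m=(m_{ab})_{a\ne b}$ of nonnegative integers. We set
\[
Z^m=\prod_{a\neq b} Z_{ab}^{m_{ab}},\quad |m|=\sum m_{ab},\quad \bar m_{ab}=m_{ba},\quad \Omega(m)=\sum m_{ab}(e_a-e_b),
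\]
and we define $\one_{ab}$ by $Z^{\one_{ab}}=Z_{ab}$. Multi-indices are ordered componentwise.

A pair $(a,b)$ \emph{occurs} in $m$ if $m_{ab}>0$. We call $m$ \emph{raising} if $a>b$ for all pairs that occur, and \emph{lowering} if $\bar m$ is raising. The raising part $m^+$ of $m$ is obtained by deleting the pairs with $a<b$. To $\nu=(j,m)$ we attach a monomial, a degree and a frequency:
\[
z^\nu=Z^mz_j\in\hh,\qquad |\nu|=|m|,\qquad \omega(\nu)=e_j+\Omega(m).
\]
By (H3), $\omega(\nu)\ne0$ if $|\nu|\le N$. Also $\omega(j,m)>0$ if $m$ is raising and $|m|\ge N$.

\begin{definition}
Let $\cA_j$ be the set of raising $m$ such that $b<j$ for all $(a,b)$ occurring in $m$. Let
\begin{align*}
\cP&=\{(j,m):\ |m|\le N,\ \omega(j,m^+)<0\},\\
\cM&=\{(j,m):\ m\in\cA_j,\ \omega(j,m)>0,\ \omega(j,m')<0\text{ for all }m'<m\}.
\end{align*}
Finally let $\Lambda=\omega(\cM)$, $\cM_L=\{\mu\in\cM:\omega(\mu)=L\}$ and $\Theta(z)=\sum_{\mu\in\cM}|z^\mu|$.
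\end{definition}

Elements of $\cP$ have negative frequency. Elements of $\cM$ have degree between $1$ and $N$.

\begin{lemma}\label{lem:comb}
Let $|z|\le1$. If $\nu\notin\cP\cup\cM$, then $|z^\nu|\le|z|^2\Theta(z)$. Furthermore $|Z_{ab}|^{N+1}\le\Theta(z)$ for $a\ne b$.
\end{lemma}

\begin{proof}
Let $\nu=(j,m)$. If $|m|>N$, replacing each $Z_{ab}$ with $a<b$ by $Z_{ba}$ does not change $|z^\nu|$. So we may suppose that $\nu\notin\cM$ and $\omega(j,m^+)>0$. We find $\nu'=(j',m')$ with
\[
|\nu'|=|\nu|-1,\qquad \omega(j',m'^+)>0,\qquad |z^\nu|\le|z|^2|z^{\nu'}| .
\]
If $m$ is not raising, delete a factor $Z_{ab}$ with $a<b$. If $m$ is raising and $\omega(j,m'')>0$ for some $m''<m$, delete a factor of $Z^{m-m''}$. In the remaining case $m$ is raising and some $(a,b)$ with $b\ge j$ occurs in it. Then take $\nu'=(a,m-\one_{ab})$. Indeed $\omega(\nu')=\omega(\nu)+e_b-e_j>0$, and $|Z_{ab}||z_j|\le|z_b||z_j||z_a|$.

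Monomials of degree $0$ have negative frequency, so the iteration of this step ends in $\cM$. This proves the first claim. For the second, let $a>b$ and note that $(a,N\one_{ab})\notin\cP$ and $|Z_{ab}|\le|z_a|$.
\end{proof}

\begin{lemma}\label{lem:A}
Let $m\in\cA_j$ and $1\le|m|\le N$. Then $\omega(j,m)$ is not an eigenvalue of $H$. If $\Omega(m)=e_a-e_b$, then $\one_{ab}\in\cA_j$.
\end{lemma}

\begin{proof}
Let $b_0<j$ be the smallest second index of a pair occurring in $m$. Expanding $\Omega(m)=\sum k_le_l$, we have $k_l=0$ for $l<b_0$ and $k_{b_0}<0$. So $e_j+\Omega(m)-e_l$ is a nontrivial integer combination of the eigenvalues, and it is nonzero by (H3). If $\Omega(m)=e_a-e_b$, then (H3) forces $b=b_0$, and $a>b$ since $\Omega(m)>0$.
\end{proof}

\section{Invariants}\label{sec:inv}

The map $\cN$ is Lipschitz on bounded sets of $L^2$ and of $H^1$. The components of $u$ all solve one linear equation with the real potential $V+w*|u|^2$. So solutions are global, $\gamma(t)$ is unitarily equivalent to $\gamma_0$, and the \emph{Gram operator} on $\hh$,
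\[
\mathcal G(u)=\int u(x)\otimes\overline{u(x)}\,dx,\qquad\text{where }(v\otimes\bar v')\xi:=(\xi|v')v,
\]
is conserved. It has the same nonzero eigenvalues as $\gamma$, and its trace is $\|u\|_{L^2}^2$. If $u_0\in H^1$ the energy is conserved too.

For $\sigma=\rho_\gamma-\rho_{\gamma_p}$ we have
\begin{equation}\label{eq:Eexp}
E(\gamma)-E(\gamma_p)=\tr H_p(\gamma-\gamma_p)+\tfrac12\langle w*\sigma,\sigma\rangle .
\end{equation}
The last term is $O(\|\gamma-\gamma_p\|_1^2)$, where $\|\cdot\|_1$ is the trace norm. Since the $\phi_j(p)$ are normalized eigenfunctions of $H_p$, it follows that
\begin{equation}\label{eq:dE}
\partial_{p_j}E(\gamma_p)=E_j(p)<0 .
\end{equation}

\section{Refined profile}\label{sec:profile}

In this section $p$ and the $Z_{ab}$ with $a\ne b$ are treated as independent variables. We work with finite sums $\sum f_m(p)Z^m$ and $\sum f_\nu(p)z^\nu$ with smooth real coefficients. They are paired by the rule
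\[
(z^{(a,m)}|z^{(b,m')})=Z^{m+\bar m'}Z_{ab},\qquad Z_{aa}=p_a .
\]
We look for a profile and a vector field of the form
\[
\Phi=\sum_{\nu\in\cP}\phi_\nu(p)z^\nu,\qquad X_k=\sum_{\nu\in\cP,\ \omega(\nu)=e_k}c_\nu(p)z^\nu .
\]
Let $\cD$ be the derivation defined by $\cD z_k=X_k$ and, also for $a=b$, by
\[
\cD Z_{ab}=(X_a|z_b)-(z_a|X_b).
\]
It preserves frequencies. For any such sum $f$ and any $C^1$ curve $z(t)$ in $\hh^n$,
\begin{equation}\label{eq:chain}
\im\frac d{dt}f(z)=\cD f(z)+\im\,df(z)\,r,\qquad r:=\dot z+\im X(z).
\end{equation}
The residual of the profile is the finite sum
\[
R:=H\Phi+\big(w*(\Phi|\Phi)\big)\Phi-\cD\Phi=\sum_\nu R_\nu(p)z^\nu .
\]

\begin{proposition}\label{prop:profile}
For $p$ near $0$ there are smooth real $\phi_\nu(p)\in\Sigma$ and $c_\nu(p)$, with $\phi_{(j,0)}=\phi_j(p)$ and $c_{(j,0)}=E_j(p)$, such that $R_\nu=0$ for all $\nu\in\cP$. With $G_\mu:=R_\mu(0)$ we have, for small $z$,
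\begin{equation}\label{eq:res}
\Big\|R(z)-\sum_{\mu\in\cM}G_\mu z^\mu\Big\|_\Sigma\lesssim|z|^2\Theta(z).
\end{equation}
\end{proposition}

\begin{proof}
The terms of degree $0$ cancel in $\cD p_a$, and a monomial of frequency $0$ cannot have degree $1$. So $\cD p_a$ contains only terms of degree at least $2$, while $\cD Z_{ab}$ contains only terms of degree at least $1$.

Hence the equations $R_{(j,0)}=0$ are those of Proposition \ref{prop:stat}. We add the conditions $\|\phi_j(p)\|_{L^2}=1$ and solve by the implicit function theorem, using (L1) and the simplicity of $e_j$.

Let $d\ge1$, and suppose that the coefficients of degree less than $d$ are known. The unknowns are $\phi_\nu$ and $c_\nu$ with $|\nu|=d$. If $\omega(\nu)=e_k$ we require $\langle\phi_\nu,\phi_k\rangle=0$. Derivatives in $p$ of the unknowns are multiplied by some $\cD p_a$, so they do not enter in degree $d$. A pairing $(z^\nu|z_b)$, or its conjugate, has degree $d+1$, or else it has degree $d$ and contains the factor $p_b$. Therefore, for $\nu\in\cP$ of degree $d$,
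\[
R_\nu=(H-\omega(\nu))\phi_\nu-c_\nu\phi_k+F_\nu(p)+\sum_ap_aB_{\nu a}.
\]
The term $c_\nu\phi_k$ is present only if $\omega(\nu)=e_k$. The function $F_\nu$ is known, and $B_{\nu a}$ is a smooth $\Sigma$-valued function of $p$ and of the unknowns. At $p=0$ this system is linear in the unknowns, and it is invertible by (L1) because $\omega(\nu)<0$. The implicit function theorem completes the induction.

For $\nu\notin\cP$ the term $H\Phi$ does not contribute to $R_\nu$, so $R_\nu$ is a smooth $\Sigma$-valued function. Now \eqref{eq:res} follows from Lemma \ref{lem:comb} and from $|p|\le|z|^2$.
\end{proof}

We can now give (H4) its precise form:
\begin{equation}\label{eq:FGR}
\text{for each }L\in\Lambda,\quad\big(\langle\delta(H-L)G_\mu,G_{\mu'}\rangle\big)_{\mu,\mu'\in\cM_L}\ \text{ is positive definite.}
\end{equation}
For example, if $n=2$ and $2e_2>e_1$, the only monomial in $\cM$ is $Z_{21}z_2$, and its coefficient is $G=(w*(\phi_1\phi_2))\phi_2$.

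For Section \ref{sec:gen} we record how the $G_\mu$ are computed. In the rest of this paragraph all coefficients are evaluated at $p=0$, and $\phi_\nu:=0$ for $\nu\notin\cP$. The coefficient of $Z^m$ in $(\Phi|\Phi)$ is
\begin{equation}\label{eq:rho}
\rho_m=\sum_{m_1+\bar m_2+\one_{ab}=m}\phi_{(a,m_1)}\phi_{(b,m_2)} .
\end{equation}
Since $\cD\Phi$ has only negative frequencies, for $\mu=(j,m)\in\cM$ we have
\begin{equation}\label{eq:G}
G_\mu=\sum_{0\ne m'\le m}(w*\rho_{m'})\phi_{(j,m-m')} .
\end{equation}
Call $\nu=(j,m)$ \emph{monotone} if $m$ is raising or lowering. Then $Z^m$ has no nontrivial factor of frequency $0$, so the terms $\cD p_a$ do not contribute to $R_\nu$. For monotone $\nu\in\cP$ with $m\ne0$, the equation $R_\nu(0)=0$ reads
\begin{equation}\label{eq:rec}
(H-\omega(\nu))\phi_\nu-c_\nu\phi_k=-\sum_{0\ne m'\le m}(w*\rho_{m'})\phi_{(j,m-m')}+\sum n_{\nu\nu'\nu''}\,c_{\nu''}\phi_{\nu'} .
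\end{equation}
In the last sum the $n_{\nu\nu'\nu''}$ are integers, $\nu'$ and $\nu''$ are monotone and of positive degree, and $|\nu'|+|\nu''|=|\nu|$. Moreover $z^{\nu'}$ is obtained from $z^\nu$ in one of two ways:
\begin{itemize}
\item[(a)] a factor $Z^{m'}z_j$ with $m'\ne0$ is replaced by $z_l$, where $e_l=\omega(j,m')$;
\item[(b)] a factor $Z^{m'}$ with $|m'|\ge2$ is replaced by $Z_{ab}$, where $e_a-e_b=\Omega(m')$.
\end{itemize}
Formulas \eqref{eq:rho}--\eqref{eq:rec} involve only monotone indices. By induction, $G_\mu\in\Sigma$ is a continuous homogeneous polynomial of degree $|\mu|$ in $w$.

\begin{lemma}\label{lem:Dmu}
For $\mu\in\cM$ there are real constants $n_{\mu\mu'}$ such that
\[
\cD z^\mu=\omega(\mu)z^\mu+\sum_{\mu'\in\cM_{\omega(\mu)},\ |\mu'|>|\mu|}n_{\mu\mu'}z^{\mu'}+O(|z|^2\Theta(z)).
\]
\end{lemma}

\begin{proof}
All monomials in $\cD z^\mu$ have frequency $\omega(\mu)>0$, so none is in $\cP$. By Lemma \ref{lem:comb} we may discard those outside $\cM$, and evaluate the remaining coefficients at $p=0$. There the terms of degree $0$ of $X$ give $\omega(\mu)z^\mu$, and all other terms of $X$ increase the degree.
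\end{proof}

\section{Dispersion}\label{sec:disp}

Let $\epsilon=\|u_0\|_{L^2}$ be small. We have $\Phi(z)=\sum\phi_jz_j+O(|z|^3)$ and $d\Phi(z)-d\Phi(0)=O(|z|^2)$ in $\Sigma$. By the inverse function theorem we can solve $\langle\Phi(z),\phi_k\rangle=\langle u,\phi_k\rangle$, $k=1,\dots,n$, for $z$. By conservation of mass this gives, for all $t$,
\begin{equation}\label{eq:dec}
u=\Phi(z)+\eta,\qquad \eta=P_c\eta,\qquad |z|+|\dot z|+\|\eta\|_{L^2}\lesssim\epsilon .
\end{equation}

\begin{theorem}[Main estimates]\label{thm:est}
If $\epsilon$ is small enough, $k\in\{0,1\}$ and $u_0\in H^k$, then
\[
\|\Theta(z)\|_{L^2(\R_+)}\lesssim\epsilon,\qquad \|\eta\|_{L^2(\R_+,W^{k,6})}\lesssim\|u_0\|_{H^k},
\]
and there is $\eta_+\in H^k$ with $\|\eta(t)-e^{\im t\Delta}\eta_+\|_{H^k}\to0$ as $t\to+\infty$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:est} implies Theorem \ref{thm:main}]
The function $\Theta(z(t))$ is Lipschitz and square integrable, so it tends to $0$. By Lemma \ref{lem:comb}, $Z_{ab}(t)\to0$ for $a\ne b$. Hence
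\begin{equation}\label{eq:Phias}
\Phi(z(t))=\sum_j\phi_j(p(t))z_j(t)+o(1)\quad\text{in }\Sigma .
\end{equation}
We have $e^{\im t\Delta}\eta_+\to0$ in $L^2_{\rm loc}$, and $\mathcal G(e^{\im t\Delta}\eta_+)=\mathcal G(\eta_+)$. The $\phi_j(p)$ are orthonormal. So the conservation of $\mathcal G$ gives, in operator norm,
\[
\sum_jz_j(t)\otimes\overline{z_j(t)}\longrightarrow B:=\mathcal G(u_0)-\mathcal G(\eta_+).
\]
The $n$ largest eigenvalues of the operator on the left are the eigenvalues of the matrix $(Z_{ab})=\operatorname{diag}(p(t))+o(1)$. Thus every limit point of $p(t)$ is a permutation of the $n$ largest eigenvalues of $B$. The set of limit points is finite and connected, so $p(t)$ has a limit $p_+$. Now \eqref{eq:asy} and claim (1) follow from \eqref{eq:Phias}. Claim (2) follows from $B\le\mathcal G(u_0)$ and the min--max principle.

If $u_0\in H^1$, then $e^{\im t\Delta}\eta_+\to0$ in $L^6$. So the free wave contributes only its kinetic energy to $E(\gamma(t))$ in the limit. This gives claim (3).
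\end{proof}

\subsection{Proof of Theorem \ref{thm:est}}

By \eqref{eq:u} and \eqref{eq:chain},
\begin{equation}\label{eq:full}
\im\dot\eta+\im\,d\Phi(z)r=H\eta+R(z)+\cN(u)-\cN(\Phi),
\end{equation}
where
\[
\cN(u)-\cN(\Phi)=(w*|u|^2)\eta+\big(w*\operatorname{Re}(u+\Phi|\eta)\big)\Phi .
\]
Young's inequality gives
\[
\|w*|u|^2\|_{W^{1,3/2}}\lesssim\epsilon^2,\qquad \|w*\operatorname{Re}(u+\Phi|\eta)\|_{W^{1,3}}\lesssim\epsilon\|\eta\|_{L^6}.
\]
Therefore $\|\cN(u)-\cN(\Phi)\|_{W^{k,6/5}}\lesssim\epsilon^2\|\eta\|_{W^{k,6}}$. Pairing \eqref{eq:full} with the eigenfunctions and using \eqref{eq:res}, we get
\begin{equation}\label{eq:r}
|r|\lesssim\Theta+\epsilon^2\|\eta\|_{L^6}.
\end{equation}
We now apply $P_c$ to \eqref{eq:full}. Since $P_c\,d\Phi(0)=0$,
\begin{equation}\label{eq:eta}
\im\dot\eta=H\eta+P_c\sum_{\mu\in\cM}G_\mu z^\mu+P_cF,\qquad \|F\|_{W^{k,6/5}}\lesssim\epsilon^2(\Theta+\|\eta\|_{W^{k,6}}).
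\end{equation}

Fix $T>0$, and put $S=\|\Theta(z)\|_{L^2(0,T)}$ and $Y_k=\|\eta\|_{L^2([0,T],W^{k,6})}$. The number $Y_k$ is finite by the free Strichartz estimates, since $Vu+\cN(u)\in L^1([0,T],H^k)$. By (L2) and \eqref{eq:eta}, for small $\epsilon$,
\begin{equation}\label{eq:Y}
Y_k\lesssim\|u_0\|_{H^k}+S .
\end{equation}

It remains to bound $S$, and this is where the FGR enters. Let
\[
I=\int_0^Te^{\im tH}P_c\sum_\mu G_\mu z^\mu(t)\,dt,\qquad y_\mu(\lambda)=\int_0^Te^{\im\lambda t}z^\mu(t)\,dt\in\hh .
\]
Up to the contribution of $F$, $\|I\|_{L^2}$ is the norm of $e^{\im TH}\eta(T)-\eta(0)$. So the mass bound in \eqref{eq:dec}, together with (L2), \eqref{eq:eta} and \eqref{eq:Y}, gives
\begin{equation}\label{eq:I}
\|I\|_{L^2}\lesssim\epsilon+\epsilon^2S .
\end{equation}
On the other hand, by the spectral theorem,
\begin{equation}\label{eq:sq}
\|I\|_{L^2}^2=\int_0^\infty\sum_{\mu,\mu'\in\cM}\big(y_\mu(\lambda)\big|y_{\mu'}(\lambda)\big)\,\langle\delta(H-\lambda)G_\mu,G_{\mu'}\rangle\,d\lambda ,
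\end{equation}
and the integrand is nonnegative. By (L3) and \eqref{eq:FGR} we can fix $\delta,c,C>0$ such that the intervals $J_L=[L-\delta,L+\delta]\subset(0,\infty)$, $L\in\Lambda$, are disjoint, and on $J_L$ the integrand is at least
\begin{equation}\label{eq:coer}
c\sum_{\mu\in\cM_L}|y_\mu|^2-C\sum_{\mu\notin\cM_L}|y_\mu|^2 .
\end{equation}

\begin{lemma}\label{lem:conc}
For $\mu\in\cM_L$ we have $\|y_\mu\|_{L^2(\R\setminus J_L)}\lesssim\epsilon^3+\epsilon^2S$.
\end{lemma}

\begin{proof}
The differential of $z\mapsto z^\mu$ is $O(\epsilon^2)$, because $|\mu|\ge1$. By \eqref{eq:chain}, Lemma \ref{lem:Dmu}, \eqref{eq:r} and \eqref{eq:Y},
\[
(\im\partial_t-L)z^\mu=\sum_{\mu'\in\cM_L,\ |\mu'|>|\mu|}n_{\mu\mu'}z^{\mu'}+q_\mu,\qquad\|q_\mu\|_{L^2(0,T)}\lesssim\epsilon^3+\epsilon^2S .
\]
Multiplying by $e^{\im\lambda t}$ and integrating by parts, we find
\[
(\lambda-L)y_\mu=\sum n_{\mu\mu'}y_{\mu'}+\int_0^Te^{\im\lambda t}q_\mu\,dt+O(\epsilon^3).
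\]
Outside $J_L$ the function $(\lambda-L)^{-1}$ is bounded and square integrable. The claim follows by Plancherel's theorem and descending induction on $|\mu|$.
\end{proof}

By Plancherel's theorem $S^2\lesssim\sum_\mu\|y_\mu\|_{L^2(\R)}^2$. From \eqref{eq:I}--\eqref{eq:coer} and Lemma \ref{lem:conc} we conclude that $S\lesssim\epsilon+\epsilon^2S$. So $S\lesssim\epsilon$, uniformly in $T$. With \eqref{eq:Y} this proves the two estimates.

Finally, \eqref{eq:eta} now gives $\im\dot\eta+\Delta\eta\in L^2(\R_+,W^{k,6/5})$. By the free Strichartz estimates, $e^{-\im t\Delta}\eta(t)$ converges in $H^k$. \qed

\section{Proof of Theorem \ref{thm:stab}}

\emph{Stability.} Let $p_1\ge\dots\ge p_n$. Set $p_{n+1}=0$, $E_{n+1}=e_n/2$, $E_j=E_j(p)$ for $j\le n$, $d=\|\gamma_0-\gamma_p\|_E$ and $\epsilon^2=|p|+d$. Let $\Pi_k$ be the orthogonal projection on the span of $\phi_1(p),\dots,\phi_k(p)$, and let $\Pi^\perp=1-\Pi_n$. For $\gamma=\gamma(t)$ put
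\[
a_k=\tr\Pi_k(\gamma_p-\gamma)+d,\qquad b=\|\Pi^\perp\gamma\Pi^\perp\|_E,\qquad D=b+\sum_ka_k .
\]
By Ky Fan's inequality, $\tr\Pi_k\gamma$ is at most the sum of the $k$ largest eigenvalues of $\gamma_0$. So $a_k\ge0$. We have
\[
H_p-E_{n+1}=-\sum_{k=1}^n(E_{k+1}-E_k)\Pi_k+(H_p-E_{n+1})\Pi^\perp ,
\]
and $H_p-E_{n+1}\gtrsim1-\Delta$ as forms on the range of $\Pi^\perp$. Hence \eqref{eq:Eexp} and the conservation of energy and trace give
\begin{equation}\label{eq:D}
D\lesssim d+\|\gamma-\gamma_p\|_1^2 .
\end{equation}
Since $\gamma_p=\sum(p_k-p_{k+1})\Pi_k$ and $\tr\gamma^2$ is conserved,
\[
\tr(\gamma-\gamma_p)^2=\tr\gamma_0^2-\tr\gamma_p^2+2\sum_k(p_k-p_{k+1})(a_k-d)\lesssim d+\epsilon^2D .
\]
This controls the finite dimensional block $\Pi_n(\gamma-\gamma_p)\Pi_n$. As $\gamma\ge0$, the Cauchy--Schwarz inequality gives $\|\Pi^\perp\gamma\Pi_n\|_E^2\lesssim\epsilon^2b$. Also $\tr\Pi^\perp\gamma\lesssim\min(b,\epsilon^2)$. Therefore
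\[
\|\gamma-\gamma_p\|_1^2\lesssim d+\epsilon^2D,\qquad\|\gamma-\gamma_p\|_E^2\lesssim d+\epsilon^2D+D^2 .
\]
For small $\epsilon$, the first bound and \eqref{eq:D} give $D\lesssim d$. The second then proves stability.

\medskip
\emph{Instability.} Let $p_a<p_b$ for some $a<b$. Let $U_s$ be the rotation by the angle $s$ in the plane of $\phi_a(p)$ and $\phi_b(p)$, and take $\gamma_0=U_s\gamma_pU_s^*$. Then $\|\gamma_0-\gamma_p\|_E\lesssim(p_b-p_a)|s|$. By \eqref{eq:Eexp}, for small $p$ and small $s\ne0$,
\begin{equation}\label{eq:lower}
E(\gamma_0)-E(\gamma_p)=-(p_b-p_a)(E_b-E_a)\sin^2s+O\big((p_b-p_a)^2s^2\big)<0 .
\end{equation}
Suppose that $\gamma_p$ is stable. By claim (1) of Theorem \ref{thm:main}, $\|\gamma_{p_+}-\gamma_p\|_1\to0$ as $s\to0$. The map $p\mapsto(\langle\gamma_p\phi_j,\phi_j\rangle)_j$ is a diffeomorphism near $0$, so $p_+\to p$. Hence, for small $s$, $p_i>p_k$ implies $p_{+i}>p_{+k}$.

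Fix $k$ and let $l=1+\#\{i:p_i>p_k\}$. The $l$-th largest entry of $p_+$ is at least $p_{+k}$, and the $l$-th largest eigenvalue of $\gamma_0$ is $p_k$. By claim (2), $p_{+k}\le p_k$. This holds for every $k$, so \eqref{eq:dE} and claim (3) give
\[
E(\gamma_0)=E(\gamma_{p_+})+\|\nabla\eta_+\|_{L^2}^2\ge E(\gamma_{p_+})\ge E(\gamma_p).
\]
This contradicts \eqref{eq:lower}. \qed

\section{Proof of Theorem \ref{thm:gen}}\label{sec:gen}

By Section \ref{sec:profile}, the determinant of each matrix in \eqref{eq:FGR} is a continuous polynomial in $w$. A product of nonzero polynomials is nonzero, and the zero set of a nonzero continuous polynomial is closed and nowhere dense. So it suffices to find, for each $L\in\Lambda$, one $w$ for which the matrix is positive definite.

Let $\kappa_j=\sqrt{-e_j}$. Since $V$ has compact support, we have the following two facts.

\begin{itemize}
\item[(F1)] From $\phi_j=-(-\Delta+\kappa_j^2)^{-1}V\phi_j$ we get $|\phi_j(x)|\lesssim\langle x\rangle^{-1}e^{-\kappa_j|x|}$ and, for $\theta\in S^2$,
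\[
\lim_{R\to\infty}Re^{\kappa_jR}\phi_j(x+R\theta)=A_j(\theta)e^{-\kappa_j\theta\cdot x},\qquad A_j(\theta)=-\frac1{4\pi}\int e^{\kappa_j\theta\cdot y}V\phi_j\,dy .
\]
The function $A_j$ is real analytic. If it were identically zero, the expansion of $\phi_j$ in spherical harmonics would vanish outside a ball, which unique continuation forbids. Unique continuation also gives $\phi_a\phi_b\not\equiv0$.
\item[(F2)] For $\omega<0$ and $0<\delta<\sqrt{-\omega}$, the kernel of $(H-\omega)^{-1}$ is $O(e^{-\delta|x-y|}/|x-y|)$. The same holds for the reduced resolvent when $\omega$ is an eigenvalue. This follows from the second resolvent identity.
\end{itemize}

In the next two subsections we fix $j\ge2$ and $\beta$ with $\kappa_j<\beta<\kappa_{j-1}$. If $\one_{ab}\in\cA_j$, then $b<j$, and so $|\phi_a\phi_b|\lesssim e^{-\beta|x|}$.

\subsection{A model without trap}

Let $0<\kappa<\beta$, $\theta\in S^2$ and $h\in C_c^\infty(\R^3,\R)$. For $m\in\cA_j$ define $f_0=e^{-\kappa\theta\cdot x}$ and
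\begin{equation}\label{eq:free}
g_m=\sum_{m_{ab}>0}\big(h*(\phi_a\phi_b)\big)f_{m-\one_{ab}},\qquad f_m=-\big(-\Delta+\kappa^2-\Omega(m)\big)^{-1}g_m .
\end{equation}
Thus $g_m=g_m[\kappa,\theta,h]$ is defined when $\Omega(m')<\kappa^2$ for all $m'<m$, and it decays exponentially. It is a sum of chains. Each chain starts from $f_0$ and applies alternately a potential $h*(\phi_a\phi_b)$ and a free resolvent.

\begin{lemma}\label{lem:free}
Let $L>0$. Let $\mathcal S\subset\cA_j$ be a finite set of $m$ with $\Omega(m)=L+\kappa^2$ and with $\Omega(m')<\kappa^2$ for all $m'<m$. Let $O\subset S^2$ be open and nonempty. If
\begin{equation}\label{eq:rel}
\sum_{m\in\mathcal S}\alpha_m\,\widehat{g_m[\kappa,\theta,h]}(\xi)=0\quad\text{for all }h,\ \theta\in O,\ |\xi|^2=L,
\end{equation}
then all the constants $\alpha_m$ vanish.
\end{lemma}

\begin{proof}
Since $g_m$ is homogeneous of degree $|m|$ in $h$, we may assume that all $m\in\mathcal S$ have the same degree $d$. We argue by induction on $d$, for all $\kappa$ and $O$ at once. By (H3) the numbers $e_a-e_b$ with $a>b$ are distinct.

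If $d=1$, then $\mathcal S$ has a single element $\one_{ab}$, and
\[
\hat g(\xi)=\hat h(\xi-\im\kappa\theta)\,\widehat{\phi_a\phi_b}(\xi-\im\kappa\theta).
\]
Suppose that the last factor vanishes for all $|\xi|^2=L$ and $\theta\in O$. Then it vanishes on a neighborhood of these points in the product of the two complexified spheres. The map $(\xi,\theta)\mapsto\xi-\im\kappa\theta$ is a submersion where $\xi$ and $\theta$ are not parallel. So $\widehat{\phi_a\phi_b}$, which is holomorphic in $|\operatorname{Im}\zeta|<\beta$, vanishes identically. This is impossible, and the case $d=1$ follows.

Let $d\ge2$, and suppose that $\alpha\ne0$. Discard the $m$ with $\alpha_m=0$. For each pair $(a,b)$ occurring in some $m\in\mathcal S$, define $\kappa_{ab}\in(0,\kappa)$ by $\kappa_{ab}^2=\kappa^2-(e_a-e_b)$. Let $(a_0,b_0)$ be the unique pair for which $\kappa_{ab}$ takes its smallest value $\kappa_*$.

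Take $\theta\in O$, and $\theta'\in S^2$ so close to $\theta$ that $\kappa\,\theta\cdot\theta'>\kappa_*$ and $|\kappa_{ab}\theta'-\kappa\theta|<\beta$ for all these pairs. In \eqref{eq:rel} replace $h$ by $h+s\,h_1(\cdot+D\theta')$, with $h_1\in C_c^\infty$, and differentiate at $s=0$. In each of the resulting chains exactly one potential is translated.

If it is not the first potential, the chain is bounded in $L^1$ as $D\to\infty$. If it is the first, say $U=h_1*(\phi_a\phi_b)$, then after the first resolvent we have the function
\[
f^D(x)=-e^{\kappa D\theta\cdot\theta'}\int\frac{e^{-\kappa_{ab}|x-y+D\theta'|}}{4\pi|x-y+D\theta'|}\,U(y)e^{-\kappa\theta\cdot y}\,dy .
\]
We use the inequalities $|x-y+D\theta'|\ge D+\theta'\cdot(x-y)$ and $D\le|x-y+D\theta'|+|x|+|y|$. They show that $De^{(\kappa_{ab}-\kappa\theta\cdot\theta')D}f^D(x)$ is $O(\langle x\rangle e^{\kappa_{ab}|x|})$, uniformly in $D$, and that it converges pointwise to
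\[
-\frac1{4\pi}\,e^{-\kappa_{ab}\theta'\cdot x}\int U(y)e^{(\kappa_{ab}\theta'-\kappa\theta)\cdot y}\,dy .
\]
The next potential in the chain is $O(e^{-\beta|x|})$, so we can pass to the limit in the rest of the chain.

Multiply the differentiated relation by $De^{(\kappa_*-\kappa\theta\cdot\theta')D}$ and let $D\to\infty$. Only the chains whose first potential is translated and has indices $(a_0,b_0)$ survive. With $\zeta=\im(\kappa_*\theta'-\kappa\theta)$ we obtain
\[
\hat h_1(\zeta)\,\widehat{\phi_{a_0}\phi_{b_0}}(\zeta)\sum_{m_{a_0b_0}>0}\alpha_m\,\widehat{g_{m-\one_{a_0b_0}}[\kappa_*,\theta',h]}(\xi)=0 .
\]
The map $(\theta,\theta')\mapsto\kappa_*\theta'-\kappa\theta$ is a submersion where $\theta'\ne\pm\theta$. So we can fix $\theta$ and $h_1$ such that the factor in front of the sum is nonzero for $\theta'$ in a nonempty open set. By the induction hypothesis, $\alpha_m=0$ whenever $(a_0,b_0)$ occurs in $m$. This contradicts the choice of $(a_0,b_0)$.
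\end{proof}

\subsection{Interactions supported far from the origin}

Let $h_1,\dots,h_\ell\in C_c^\infty(\R^3,\R)$ and $\theta_1,\dots,\theta_\ell\in S^2$, with $\theta_i\ne\pm\theta_l$ for $i\ne l$. Put $\theta_{-i}=-\theta_i$ and $h_{-i}(x)=h_i(-x)$, and consider the even function
\[
w_R(x)=\sum_{0<|i|\le\ell}h_i(x-R\theta_i).
\]
Fix $\delta>0$ with $2\delta<\beta-\kappa_j$ and $2\delta<\sqrt{-\omega(\nu)}$ for all $\nu\in\cP$. Let $\varpi_R(x)=\sum_ie^{-\delta|x-R\theta_i|}$.

\begin{lemma}\label{lem:far}
Let $\mu=(j,m)\in\cM$, and let $\widetilde G_\mu=Re^{\kappa_jR}G_\mu$, where $G_\mu$ is computed with $w=w_R$. Then $|\widetilde G_\mu|\lesssim\varpi_R$ uniformly in large $R$, and for all $i$ and $x$
\[
\lim_{R\to\infty}\widetilde G_\mu(x+R\theta_i)=A_j(\theta_i)\,g_m[\kappa_j,\theta_i,h_i](x).
\]
\end{lemma}

\begin{proof}
All coefficients are evaluated at $p=0$, and all limits are as $R\to\infty$.

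\textbf{Step 1.} \emph{For monotone $\nu\in\cP$ with $|\nu|\ge1$ we have $c_\nu\to0$ and $\|e^{\delta|x|}\phi_\nu\|_{L^\infty}\to0$.}

We use induction on $|\nu|$. By \eqref{eq:rho}, the $\rho_{m'}$ in \eqref{eq:rec} involve only coefficients of lower degree, so they are $O(e^{-\delta|x|})$. Hence $w_R*\rho_{m'}$ is bounded and tends to $0$ locally uniformly. In \eqref{eq:rec} it multiplies either an eigenfunction, which decays faster than $e^{-\delta|x|}$, or a coefficient that tends to $0$. The last sum in \eqref{eq:rec} tends to $0$ as well. The claim follows from (F2).

\textbf{Step 2.} \emph{If $\nu=(b,m)\in\cP$, with $b<j$ and $m\ne0$ lowering, then $\|e^{\beta|x|}\phi_\nu\|_{L^\infty}\to0$.}

We have $\omega(\nu)\le e_{j-1}<-\beta^2$ and $\kappa_b>\beta$. The operations (a) and (b) after \eqref{eq:rec} preserve this class of indices. So the induction of Step 1 works with $\beta$ in place of $\delta$.

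\textbf{Step 3.} Let $0\ne m\in\cA_j$. In each term of \eqref{eq:rho}, $b<j$, $m_1$ is raising and $m_2$ is lowering. If $|m|\ge2$, one of $m_1,m_2$ is nonzero. By Steps 1 and 2,
\[
|w_R*\rho_m|\le C_m(R)\sum_ie^{-\beta|x-R\theta_i|},
\]
where $C_m(R)$ is bounded, and $C_m(R)\to0$ if $|m|\ge2$. For $m=\one_{ab}$ we have $\rho_m=\phi_a\phi_b$, and $(w_R*\rho_m)(x+R\theta_i)\to(h_i*(\phi_a\phi_b))(x)$.

\textbf{Step 4.} Put $\tilde\phi_m=Re^{\kappa_jR}\phi_{(j,m)}$ for $m\in\cA_j$ with $(j,m)\in\cP$. By (F1), for every $i$,
\[
|\tilde\phi_0(x)|\lesssim\langle x-R\theta_i\rangle e^{\kappa_j|x-R\theta_i|}.
\]
So the products of $\tilde\phi_0$ with the potentials of Step 3 are $O(C_m(R)\varpi_R)$. We claim that, for $m\ne0$,
\[
|\tilde\phi_m|\lesssim\varpi_R,\qquad\tilde\phi_m(x+R\theta_i)\to A_j(\theta_i)f_m[\kappa_j,\theta_i,h_i](x).
\]
We argue by induction on $|m|$, using \eqref{eq:rec} multiplied by $Re^{\kappa_jR}$.

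By Lemma \ref{lem:A}, $\omega=\omega(j,m)$ is not an eigenvalue, operation (a) does not occur, and operation (b) stays in $\{j\}\times\cA_j$. So the last sum in \eqref{eq:rec} is $o(1)\varpi_R$, by Step 1 and the induction hypothesis. By Step 3 the same is true of the terms with $|m'|\ge2$. The terms with $|m'|=1$ are $O(\varpi_R)$, and after translation by $R\theta_i$ they converge to $-A_j(\theta_i)g_m$.

By (F2), $|\tilde\phi_m|\lesssim\varpi_R$. In particular $V\tilde\phi_m\to0$ uniformly. So in the limit $(H-\omega)^{-1}$ may be replaced by the free resolvent, and we obtain \eqref{eq:free}. This proves the claim.

The same computation, applied to \eqref{eq:G}, proves the lemma.
\end{proof}

\subsection{Conclusion}

Fix $L\in\Lambda$. For $\mu=(j,m)\in\cM_L$ let $K_\mu[\theta,h]$ be the restriction to the sphere $|\xi|^2=L$ of
\[
A_j(\theta)\,\widehat{g_m[\kappa_j,\theta,h]}.
\]
We claim that if $\sum_\mu\alpha_\mu K_\mu[\theta,h]=0$ for all $\theta$ and $h$, then $\alpha=0$. Translating $h$ by $y$ multiplies $K_\mu(\xi)$ by $e^{-\im\xi\cdot y}e^{-\kappa_j\theta\cdot y}$. These exponentials are linearly independent for different $j$, so the relation holds for each $j$ separately. The claim now follows from Lemma \ref{lem:free}, with $O=\{A_j\ne0\}$.

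Since $\cM_L$ is finite, there are finitely many pairs $(\theta_i,h_i)$, $1\le i\le\ell$, such that the Hermitian form
\[
Q(\alpha)=\sum_{i=1}^\ell\Big\|\sum_\mu\alpha_\mu K_\mu[\theta_i,h_i]\Big\|_{L^2(|\xi|^2=L)}^2
\]
is positive definite. By continuity we may move the $\theta_i$ slightly so that $\theta_i\ne\pm\theta_l$ for $i\neq l$. Take $w=w_R$.

By Lemma \ref{lem:far} and dominated convergence, uniformly on $|\xi|^2=L$,
\[
\widehat{\widetilde G_\mu}(\xi)=\sum_{0<|i|\le\ell}e^{-\im R\theta_i\cdot\xi}K_\mu[\theta_i,h_i](\xi)+o(1).
\]
The bound $|\widetilde G_\mu|\lesssim\varpi_R$ gives $V(-\Delta-L-\im0)^{-1}\widetilde G_\mu=O(1/R)$ uniformly. By the resolvent identity and the limiting absorption principle, $V(H-L-\im0)^{-1}\widetilde G_\mu\to0$ in $L^1$.

We insert these two facts in (L3). The cross terms between different $i$ tend to $0$, because the Fourier transform of a continuous density on the sphere vanishes at infinity. Hence the matrix $\big(\langle\delta(H-L)\widetilde G_\mu,\widetilde G_{\mu'}\rangle\big)$ converges, and its limit is at least $(16\pi^3\sqrt L)^{-1}Q$. So it is positive definite for large $R$. Each $\widetilde G_\mu$ is a positive multiple of $G_\mu$, and therefore the matrix in \eqref{eq:FGR} is positive definite for $w=w_R$. \qed

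\end{document}
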